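\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Square Root Domains of Local Forms]{On Square Root Domains of Local Forms and Kato's Problem on Arbitrary Open Sets}
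\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gq$ be a bounded and coercive sesquilinear form on $W^{1,2}(\R^n)\cap L^2(\mu)$, where $\mu$ is any, possibly infinite, measure that does not charge sets of capacity zero. We prove that if $\gq$ is local, then the associated operator $T$ satisfies
$$
\dom\big(T^{1/2}\big)=\dom(\gq)=\dom\big((T^*)^{1/2}\big),
$$
with homogeneous estimates independent of $\mu$.

As a consequence, the Dirichlet realization of
$$
-\dv(a\nabla\,\cdot\,)+B_1\cdot\nabla+\dv(B_2\,\cdot\,)+V
$$
has the square root property on every open set $\Omega\subseteq\R^n$, even for systems with distributional coefficients, as soon as its form is bounded and coercive. On Lipschitz domains the same holds for mixed boundary conditions with an arbitrary closed Dirichlet part. For Neumann boundary conditions we show that the square root property fails on some bounded, simply connected planar domain, with a scalar coefficient arbitrarily close to $1$.
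\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The purpose of this paper is to find out what has to be assumed about an open set $\Omega\subseteq\R^n$ and about the coefficients of
\begin{equation}\label{1.1}
M=-\dv(a\nabla\,\cdot\,)+B_1\cdot\nabla+\dv(B_2\,\cdot\,)+V
\end{equation}
in order that the realization of $M$ in $L^2(\Omega)$ given by a closed sectorial form $\gq$ satisfies
\begin{equation}\label{1.2}
\dom\big(M^{1/2}\big)=\dom(\gq)=\dom\big((M^*)^{1/2}\big).
\end{equation}

The question goes back to Kato \cite{Ka61}, \cite{Ka62} and Lions \cite{Li62}. McIntosh \cite{Mc72} showed that \eqref{1.2} is false for abstract forms. For $-\dv(a\nabla\,\cdot\,)$ with bounded complex elliptic coefficients it was proved on $\R$ in \cite{CMM82}, on $\R^n$ in \cite{AHLMT02}, and on Lipschitz domains in \cite{AT03}, \cite{AKM06}.

Gesztesy, Hofmann, and Nichols \cite{GHN16} studied the stability of \eqref{1.2} under additive perturbations $B^*A$ of an operator $T_0$. Their abstract result, \cite[Theorem 2.4]{GHN16}, requires the product of the norms of $A(T_0+E)^{-1/2}$ and $B(T_0^*+E)^{-1/2}$ to decay at a Dini rate as $E\to\infty$. It yields \eqref{1.2} on strongly Lipschitz domains for $V\in L^p+L^\infty$, $p>n/2$. By a separate argument they reached the critical classes $B_j\in L^n+L^\infty$, $V\in L^{n/2}+L^\infty$ on $\R^n$, $n\ge3$, with a homogeneous estimate when the critical norms are small. Later work covers sectorial potentials for which $-\Delta+|V|$ has some extra regularity \cite{Ba20}, reverse H\"older potentials \cite{MT25}, and real antisymmetric leading coefficients in BMO \cite{EH18}.

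On the geometric side, the most general established result known to us is due to Bechtel, Egert, and Haller-Dintelmann \cite{BEH20}. They assume that the Dirichlet part of the boundary is Ahlfors--David regular and that $\Omega$ is locally uniform near the Neumann part. Robin conditions were added recently in \cite{BR26}. The Dirichlet result on arbitrary open sets, with $B_1=B_2=0$ and a sectorial potential $V\in L^1_{\rm loc}$ (Corollary \ref{c4.3}\,$(i)$ below), was announced by Bailey and Ouhabaz \cite{BO19}, and the statement is theirs. To our knowledge that preprint was withdrawn, and the later paper \cite{BHSTW24} quotes \cite{BEH20} as the state of the art. We do not use \cite{BO19}.

Our principal result, Theorem \ref{t2.2}, says that for forms on a large class of Sobolev spaces, \emph{locality alone} implies \eqref{1.2}. Together with a counterexample it gives the following picture.

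$(i)$ For Dirichlet boundary conditions, \eqref{1.2} holds on every open set, in every dimension, whenever the form of $M$ is bounded and coercive in a norm $(\|\nabla u\|^2+\|W^{1/2}u\|^2)^{1/2}$, $0\le W\in L^1_{\rm loc}$. The coefficients may be matrix-valued distributions. No smallness, decay, or integrability condition is imposed (Theorem \ref{t4.2}).

$(ii)$ On Lipschitz domains the same is true for Neumann, Robin, and mixed boundary conditions, the Dirichlet part being any closed set (Theorem \ref{t4.6}).

$(iii)$ For Neumann boundary conditions on general domains, \eqref{1.2} is false in every dimension $n\ge2$, even without lower-order terms (Theorem \ref{t5.1}).

We do not characterize the domains that are admissible for Neumann conditions. In particular, item $(ii)$ does not cover the non-Lipschitz Neumann boundaries of \cite{BEH20}, \cite{BR26}.

The proof is not perturbative and does not use the solution of Kato's problem on $\R^n$. We deduce \eqref{1.2} from an analog of Dorronsoro's theorem \cite{Do85} in which affine functions are replaced by local solutions of $Mu=0$. It then suffices to know how well constants and linear functions are approximated by solutions. For linear functions we adapt the $T(b)$ strategy of \cite{AT98} and the sectorial stopping time argument of \cite{HM02}, \cite{HLM02}, \cite{AHLMT02}. The main new step concerns the constants, which are neither solutions nor, in general, locally in the form domain. For them we prove a capacitary estimate, Lemma \ref{l3.3}, by testing with a function that counts generations of stopping cubes. We also use Widman's hole filling \cite{Wi71}, Maz'ya's truncation \cite{Ma11}, and Kinnunen's idea of differentiating a maximal function \cite{Ki97}. The approximation of graphs by domains with thin passages in the counterexample is classical (cf., e.g., \cite{CdV87}).

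Section \ref{s2} states the abstract theorem and reduces it to the approximation theorem, which is proved in Section \ref{s3}. Section \ref{s4} contains the applications to \eqref{1.1}, and Section \ref{s5} the counterexample. Appendix \ref{sA} collects the facts on dyadic cubes that we need.

We close with some notation. Scalar products and forms are linear in the second argument, $\|\cdot\|$ is the $L^2$-norm, and matrices carry the Hilbert--Schmidt norm $|\cdot|$. Cubes are open and parallel to the axes. A cube $Q$ has center $x_Q$, side length $\ell(Q)$, and concentric dilates $cQ$, and $\av{f}{Q}$ is the mean of $f$ over $Q$. In Sections \ref{s2} and \ref{s3} the constants in $\lesssim$ and $\approx$ depend only on the numbers $n,N,\lambda,\Lambda$ of Hypothesis \ref{h2.1}, unless stated otherwise.

\section{Some Abstract Results on Local Forms}\label{s2}

We identify Sobolev functions with their quasi-continuous Borel representatives. Thus ``q.e.'' means outside a set of $W^{1,2}$-capacity zero. We recall from \cite[Chs.\ 6, 9]{AH96} that q.e.\ point is a Lebesgue point of a function in $W^{1,2}(\R^n)$, that a convergent sequence in $W^{1,2}(\R^n)$ has a subsequence converging q.e., and that for every open set $\Omega$,
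\begin{equation}\label{2.1}
W^{1,2}_0(\Omega)=\{u\in W^{1,2}(\R^n)\,|\,u=0\text{ q.e.\ on }\R^n\backslash\Omega\}.
\end{equation}
A \emph{capacitary measure} is a Borel measure $\mu$ with values in $[0,\infty]$ that vanishes on sets of capacity zero. An example is the measure $\infty_F$, for a Borel set $F$, which gives $E$ the mass $0$ if $E\cap F$ has capacity zero and the mass $\infty$ otherwise. We put
$$
\cE(u;E)=\int_E|\nabla u|^2\,dx+\int_E|u|^2\,d\mu,\qquad \cE(u)=\cE(u;\R^n),
$$
$$
\cV=\{u\in W^{1,2}(\R^n)\,|\,\cE(u)<\infty\}.
$$
By Fatou's lemma, $\cV$ is complete in the norm $(\cE(u)+\|u\|^2)^{1/2}$. It is stable under composition with Lipschitz functions that vanish at $0$, and under multiplication by bounded Lipschitz functions $\eta$, with
\begin{equation}\label{2.2}
\cE(\eta u)\le2\int|\eta|^2\,\cE(u;dx)+2\int|\nabla\eta|^2|u|^2\,dx.
\end{equation}

\begin{hypothesis}\label{h2.1}
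$(i)$ Let $n,N\in\mathbb N$ and let $\mu$ be a capacitary measure on $\R^n$.\\
$(ii)$ Let $\gq$ be a sesquilinear form on $\cV^N$ such that, for some $0<\lambda\le\Lambda$,
$$
|\gq(u,v)|\le\Lambda\,\cE(u)^{1/2}\cE(v)^{1/2},\qquad\Re\gq(u,u)\ge\lambda\,\cE(u),\qquad u,v\in\cV^N.
$$
$(iii)$ Suppose that $\gq$ is local: $\gq(u,v)=0$ whenever the supports of $u$ and $v$ are disjoint and one of them is compact.
\end{hypothesis}

Let $T$ be the m-sectorial operator associated with $\gq$ in the closure of $\cV^N$ in $L^2(\R^n)^N$. Our principal result is the following.

\begin{theorem}\label{t2.2}
Assume Hypothesis \ref{h2.1}. Then $\dom(T^{1/2})=\dom((T^*)^{1/2})=\cV^N$, and
$$
\big\|T^{1/2}u\big\|^2\approx\cE(u)\approx\big\|(T^*)^{1/2}u\big\|^2,\qquad u\in\cV^N,
$$
with constants depending only on $n$, $N$, $\lambda$, and $\Lambda$.
\end{theorem}

\begin{remark}\label{r2.3}
Replacing $\mu$ by $\mu+dx$ and $T$ by $T+E$, one obtains the result for all local, closed, sectorial forms with domain $\cV^N$. Thus square root domains are stable under \emph{every} local additive perturbation that produces such a form. Among closed sectorial forms this condition cannot be weakened. Indeed, by Kato's theorem \cite{Ka62}, if the square root domains of an m-sectorial operator and its adjoint coincide, then they coincide with the form domain.
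\end{remark}

For an open set $O$, let $\cV_0(O)$ be the closure in $\cV^N$ of the functions with compact support in $O$. We call $h\in\cV^N$ a \emph{solution in $O$} if $\gq(\phi,h)=0$ for all $\phi\in\cV_0(O)$. By locality, a function that vanishes a.e.\ in $O$ is a solution in $O$. For a cube $Q$ and $u\in L^2(Q)^N$ we define
\begin{equation}\label{2.3}
\delta_Q(u)=\ell(Q)^{-1}\inf\big\{\|u-h\|_{L^2(Q)}\,\big|\,h\text{ is a solution in }Q\big\}.
\end{equation}
This is a seminorm, and $\delta_Q(u)\le\ell(Q)^{-1}\|u\|_{L^2(Q)}$. Dyadic grids are defined in Appendix \ref{sA}, and $\cD_0$ denotes the standard one.

\begin{theorem}\label{t2.4}
Assume Hypothesis \ref{h2.1}. Then for every dyadic grid $\cD$,
$$
\sum_{Q\in\cD}\delta_Q(u)^2\lesssim\cE(u),\qquad u\in\cV^N.
$$
\end{theorem}

We postpone the proof to Section \ref{s3} and first show that Theorem \ref{t2.4} implies Theorem \ref{t2.2}.

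\begin{lemma}\label{l2.5}
Assume Hypothesis \ref{h2.1}. There is $c_0=c_0(n,N,\lambda,\Lambda)\ge1$ such that, if $t>0$ and $\ell$ is the power of $2$ in $[c_0t,2c_0t)$, then
$$
t^{-2}\big\|u-(I+t^2T)^{-1}u\big\|^2\lesssim\sum_{Q\in\cD_0,\ \ell(Q)=\ell}\delta_{3Q}(u)^2,\qquad u\in\cV^N.
$$
\end{lemma}

\begin{proof}
Put $f=(I+t^2T)^{-1}u$. Fix $Q$ with $\ell(Q)=\ell\ge t$ and a solution $h$ in $3Q$, and put $p=f-h$, $g=u-h$. Then
\begin{equation}\label{2.4}
\gq(\phi,p)+t^{-2}(\phi,p)=t^{-2}(\phi,g),\qquad\phi\in\cV_0(3Q).
\end{equation}
Let $Q_r$ be the concentric cube of side $r$, and let $\Phi(r)=\cE(p;Q_r)+t^{-2}\|p\|^2_{L^2(Q_r)}$.

Given $\ell\le r<s\le3\ell$, put $d=(s-r)/5$. Choose $\eta,\zeta$ with values in $[0,1]$ and Lipschitz constants $\lesssim1/d$ as follows: $\eta=1$ on $Q_{r+2d}$ and $\eta=0$ outside $Q_{r+3d}$, while $\zeta=1$ on $Q_{r+4d}\backslash Q_{r+d}$ and $\zeta$ has compact support in $Q_s\backslash\overline{Q_r}$. Two applications of locality give
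$$
\gq(\eta p,(1-\eta)p)=\gq(\eta p,\zeta(1-\eta)p)=\gq(\zeta\eta p,\zeta(1-\eta)p).
$$
By \eqref{2.2}, the last expression is $\lesssim\cE(p;Q_s\backslash Q_r)+d^{-2}\|p\|^2_{L^2(3Q)}$ in modulus. Taking $\phi=\eta p$ in \eqref{2.4} and passing to real parts, we obtain
$$
\Phi(r)\le C[\Phi(s)-\Phi(r)]+C(s-r)^{-2}\|p\|^2_{L^2(3Q)}+Ct^{-2}\|g\|^2_{L^2(3Q)}.
$$
We add $C\Phi(r)$ to both sides and divide by $1+C$, so that $\Phi(s)$ has the coefficient $\vartheta=C/(1+C)<1$. Iteration along $r_j=3\ell-2\ell\gamma^j$, with $\vartheta^{1/2}<\gamma<1$, yields
$$
\Phi(\ell)\lesssim\ell^{-2}\|p\|^2_{L^2(3Q)}+t^{-2}\|g\|^2_{L^2(3Q)}.
$$
Since $u-f=g-p$ and $h$ was arbitrary, it follows that
$$
\|u-f\|^2_{L^2(Q)}\lesssim(t/\ell)^2\|u-f\|^2_{L^2(3Q)}+\ell^2\delta_{3Q}(u)^2.
$$
Now sum over $Q$. If $c_0$ is large, the first term on the right is absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2.2}]
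By McIntosh's quadratic estimates (\cite{Mc86}, \cite[Theorems F, G]{ADM96}), every m-accretive operator $T$ satisfies, with absolute constants,
\begin{equation}\label{2.5}
\big\|T^{1/2}u\big\|^2\approx\int_0^\infty\big\|T(T+s)^{-1}u\big\|^2\,ds=2\int_0^\infty\big\|u-(I+t^2T)^{-1}u\big\|^2\,\frac{dt}{t^3}
\end{equation}
for $u\in\dom(T^{1/2})$. Hence Lemma \ref{l2.5}, Lemma \ref{lA.1}\,$(i)$, and Theorem \ref{t2.4} give $\|T^{1/2}u\|^2\lesssim\cE(u)$ on $\dom(T)$. As $\dom(T)$ is a form core and $T^{1/2}$ is closed, $\cV^N\subseteq\dom(T^{1/2})$, with the same estimate. The adjoint form also satisfies Hypothesis \ref{h2.1}, so this holds for $T^*$ as well. Therefore, for $u\in\dom(T)$,
$$
\lambda\cE(u)\le\big|\big((T^*)^{1/2}u,T^{1/2}u\big)\big|\lesssim\cE(u)^{1/2}\big\|T^{1/2}u\big\|.
$$
Since $\dom(T)$ is a core for $T^{1/2}$ and $\cV^N$ is complete, the reverse inclusion and estimate follow. The argument for $T^*$ is the same.
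\end{proof}

\section{Approximation by Local Solutions}\label{s3}

In this section we prove Theorem \ref{t2.4}. Hypothesis \ref{h2.1} is in force, and all cubes, apart from dilates, belong to a fixed dyadic grid $\cD$. We introduce
\begin{align*}
\alpha_Q&=\sup\{\delta_Q(\zeta)^2\,|\,\zeta\in\C^N,\ |\zeta|=1\}\le\ell(Q)^{n-2},\\
\beta_Q&=\sup\{\delta_Q(\xi(x-x_Q))^2\,|\,\xi\in\C^{N\times n},\ |\xi|=1\}\le n|Q|,\\
\rho_Q(f)&=\ell(Q)^{-1}\big\|f-\av{f}{Q}-\av{\nabla f}{Q}(x-x_Q)\big\|_{L^2(Q)}.
\end{align*}
The triangle inequality shows that
\begin{equation}\label{3.1}
\big|\delta_Q(f)-\delta_Q\big(\av{f}{Q}+\av{\nabla f}{Q}(x-x_Q)\big)\big|\le\rho_Q(f).
\end{equation}
All test functions will come from Dirichlet problems on cubes.

\begin{lemma}\label{l3.1}
For $w\in\cV^N$ and a cube $S$ there is a unique $G_Sw\in\cV_0(S)$ such that $w-G_Sw$ is a solution in $S$. Moreover:\\
$(i)$ If $S_1,\dots,S_k$ are disjoint, then $\sum_j\cE(G_{S_j}w)\lesssim\cE(w)$.\\
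$(ii)$ If $w-w'$ agrees a.e.\ in $S$ with an element of $\cV_0(S)$, then $w-G_Sw=w'-G_Sw'$ a.e.\ in $S$.
\end{lemma}

\begin{proof}
By Poincar\'e's inequality, $\cV_0(S)$ is complete in the norm $\cE^{1/2}$, so the Lax--Milgram lemma applies. In $(i)$, the function $g=\sum_jG_{S_j}w$ satisfies $\gq(g,g)=\gq(g,w)$ by locality, whence $\sum_j\cE(G_{S_j}w)=\cE(g)\lesssim\cE(w)$. For $(ii)$, note that $G_S\phi=\phi$ for $\phi\in\cV_0(S)$, and $G_Sz=0$ if $z=0$ in $S$.
\end{proof}

Given $\kappa>0$, we call $Q$ \emph{$\kappa$-light} if there is $\chi\in\cV$ with
\begin{equation}\label{3.2}
0\le\chi\le1,\qquad\av{1-\chi}{Q}\le\kappa,\qquad\cE(\chi)\le\kappa^{-3}\ell(Q)^{n-2}.
\end{equation}
The other cubes are handled by an inequality of Hardy type.

\begin{lemma}\label{l3.2}
There is $\kappa_0(n)>0$ such that for $0<\kappa\le\kappa_0(n)$ and real-valued $u\in\cV$,
$$
\sum_{Q\text{ not $\kappa$-light}}\ell(Q)^{-2}\|u\|^2_{L^2(Q)}\le C(n,\kappa)\,\cE(u).
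$$
\end{lemma}

\begin{proof}
Let $H$ be the self-adjoint operator associated with $\cE$ in the $L^2$-closure of $\cV$. For $Q$ of side $\ell$ put
$$
y=(I+\ell^2H)^{-1}u,\qquad\e_Q=\rho_{3Q}(u)+\ell^{-1}\|u-y\|_{L^2(3Q)}.
$$
Lemma \ref{lA.1}\,$(i)$, $(ii)$ and the spectral theorem give $\sum_Q\e_Q^2\le C(n)\cE(u)$. It is therefore enough to find $\tau=\tau(n,\kappa)\in(0,1/6)$ such that $\ell\e_Q<\tau\|u\|_{L^2(3Q)}$ implies that $Q$ is $\kappa$-light.

Assume this inequality, and normalize $\|u\|^2_{L^2(3Q)}=|Q|$. The real affine function $p$ in the definition of $\rho_{3Q}(u)$ satisfies
$$
\|y-p\|^2_{L^2(3Q)}\le9\tau^2|Q|,\qquad\|p\|^2_{L^2(3Q)}\ge|Q|/4.
$$
By the second bound, either $\ell|\nabla p|\ge c_n$, or $|p|\ge c_n$ on $Q$. In both cases $|\{x\in Q\,|\,|p|<2s\}|\le C_ns|Q|$ for all $s>0$. With $s=\kappa/(2C_n)$ and $\tau$ small, we get
$$
|\{x\in Q\,|\,|y|<s\}|\le(C_ns+9\tau^2s^{-2})|Q|\le\kappa|Q|.
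$$
Take $0\le\eta\le1$ supported in $3Q$, with $\eta=1$ on $Q$ and $|\nabla\eta|\le2/\ell$. Testing the equation for $y$ with $\eta^2y$ gives
$$
\cE(\eta y)=\ell^{-2}\int\eta^2y(u-y)\,dx+\int|\nabla\eta|^2y^2\,dx\le C\ell^{n-2}.
$$
Thus $\chi=\min(1,|\eta y|/s)$ has $\cE(\chi)\le C(n)\kappa^{-2}\ell^{n-2}$, and \eqref{3.2} holds if $\kappa\le\kappa_0(n)$.
\end{proof}

For a finite family $\cF\subset\cD$ we define the finite number
$$
K(\cF)=\sup_{R\in\cD}|R|^{-1}\sum_{Q\in\cF,\ Q\subseteq R}\beta_Q.
$$
The next lemma is the central step of the proof.

\begin{lemma}\label{l3.3}
Let $\cF\subset\cD$ be finite and let $v\in\cV$, $0\le v\le1$. Then
$$
\sum_{Q\in\cF,\ \av{v}{Q}\ge1/4}\alpha_Q\lesssim(1+K(\cF))\,\cE(v).
$$
\end{lemma}

\begin{proof}
We may assume that $\av{v}{Q}\ge1/4$ for all $Q\in\cF$. Applying $G_S$ to each column, we define the $N\times N$ matrix-valued functions
$$
g_S=G_S(vI_N),\qquad f_S=vI_N-g_S.
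$$
The columns of $f_S$ are solutions in $S$. Let $d_S(x)$ be the distance from $x$ to $\R^n\backslash S$ in the maximum norm.

\smallskip\noindent\textbf{Step 1: Stopping cubes.}
Call $Q\in\cF$ \emph{$S$-bad} if $Q\subseteq S$ and $\av{|g_S|}{Q}>1/8$. Let $\ch(S)$, the set of \emph{children} of $S$, consist of the cubes that are maximal among the $S$-bad cubes $Q$ with $3Q\subseteq S$. A child $S'$ satisfies $\ell(S')\le\ell(S)/4$, and $d_S\ge\ell(S')$ on $S'$. Let $\cS_0$ be the set of maximal cubes of $\cF$, let $\cS_{k+1}=\bigcup_{S\in\cS_k}\ch(S)$, and let $\cS=\bigcup_k\cS_k$. Each $\cS_k$ is a disjoint family, $\cS$ is finite, and the sets $E_S=S\backslash\bigcup_{S'\in\ch(S)}S'$ are pairwise disjoint. Our aim is to bound the finite quantity
$$
X=\sum_{S\in\cS}\|\nabla f_S\|^2_{L^2(S)}.
$$

The function $z_S=g_S-\sum_{S'\in\ch(S)}g_{S'}$ has entries in $W^{1,2}_0(S)$. It equals $f_{S'}-f_S$ on each child $S'$, and its gradient equals $\nabla(vI_N-f_S)$ a.e.\ on $E_S$. Hence
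\begin{equation}\label{3.3}
Z:=\sum_{S\in\cS}\|\nabla z_S\|^2\lesssim X+\cE(v).
\end{equation}
Let $\ch^j(S)$ be the set of descendants of $S$ of order $j$, with $\ch^0(S)=\{S\}$. Then $g_S=\sum_{j\ge0}\sum_{R\in\ch^j(S)}z_R$, and $d_R\le4^{1-j}d_S$ on $R\in\ch^j(S)$. Hardy's inequality on each $R$ (Lemma \ref{lA.1}\,$(iv)$) and the Cauchy--Schwarz inequality in $j$ give
$$
\|g_S/d_S\|^2_{L^2(S)}\lesssim\sum_{j\ge0}4^{-j}\sum_{R\in\ch^j(S)}\|\nabla z_R\|^2.
$$
Summation over $S$ yields
\begin{equation}\label{3.4}
\sum_{S\in\cS}\|g_S/d_S\|^2_{L^2(S)}\lesssim Z.
\end{equation}

\smallskip\noindent\textbf{Step 2: Cutoff functions.}
We construct Lipschitz functions $0\le\psi_S\le1$, with compact support in $S$ and equal to $1$ on all children of $S$, such that
\begin{equation}\label{3.5}
\sum_{S\in\cS}\|\nabla\psi_S\|^2\lesssim Z.
\end{equation}
For $r>0$, let $A_r(x)$ be the mean of $|z_S|$ over the cube with center $x$ and side $2r$, and let $\theta_r=\min(1,(2d_S/r-1)_+)$. The product $\theta_rA_r$ is Lipschitz and has compact support in $S$. At points where $\nabla\theta_r\neq0$ one has $d_S\le2r$ throughout the averaging cube. Consequently,
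\begin{equation}\label{3.6}
|\nabla(\theta_rA_r)|\lesssim\mathcal M\big(|\nabla z_S|+1_S|z_S|/d_S\big)\quad\text{a.e.},
\end{equation}
where $\mathcal M$ is the Hardy--Littlewood maximal operator. The right-hand side does not depend on $r$, and its $L^2$-norm is $\lesssim\|\nabla z_S\|$ by Hardy's inequality.

Let $S'\in\ch(S)$. On $S'$ we have $g_S=z_S+g_{S'}$. If $\av{|z_S|}{S'}>1/16$, put $\eta_{S'}=2^{n+4}\theta_rA_r$ with $r=\ell(S')$. Then $\eta_{S'}\ge1$ on $S'$. Otherwise $\av{|g_{S'}|}{S'}>1/16$. In that case let $\eta_{S'}\ge0$ be a Lipschitz cutoff that equals $1$ on $S'$, is supported in $2S'$, and satisfies
$$
\|\nabla\eta_{S'}\|^2\lesssim\ell(S')^{n-2}\lesssim\|g_{S'}/d_{S'}\|^2_{L^2(S')}.
$$
Define $\psi_S=\min(1,\max_{S'\in\ch(S)}\eta_{S'})$, and $\psi_S=0$ if $S$ has no children. Since $|\nabla\psi_S|\le\max_{S'}|\nabla\eta_{S'}|$ a.e., \eqref{3.5} follows from \eqref{3.6} and \eqref{3.4}.

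\smallskip\noindent\textbf{Step 3: The bound $X\lesssim\cE(v)$.}
Put $\Psi=\sum_{S\in\cS}\psi_S$. The gradient of $\psi_S$ vanishes a.e.\ outside $E_S$, so by \eqref{3.5} and \eqref{3.3},
\begin{equation}\label{3.7}
\|\nabla\Psi\|^2\lesssim X+\cE(v).
\end{equation}
If $S\in\cS_k$, then each of its $k$ ancestors contributes $1$ to $\Psi$ on $S$. Hence $\Psi=k$ on $S$ outside a compact subset of $S$. For $m\in\mathbb N$, to be chosen, let
$$
w_k=v\,\big(1-|\Psi-k|/m\big)_+\in\cV,\qquad k\ge0.
$$
For $S\in\cS_k$, the function $1_S(w_k-v)$ belongs to $\cV$ and has compact support in $S$. By Lemma \ref{l3.1}\,$(ii)$, $f_S=w_kI_N-G_S(w_kI_N)$ in $S$. Lemma \ref{l3.1}\,$(i)$ then gives
$$
\sum_{S\in\cS_k}\|\nabla f_S\|^2_{L^2(S)}\lesssim\cE(w_k).
$$
At any point, $|\Psi-k|<m$ for at most $2m$ values of $k$. Therefore \eqref{2.2} and \eqref{3.7} imply
$$
X\lesssim\sum_k\cE(w_k)\le4m\,\cE(v)+4m^{-1}\|\nabla\Psi\|^2\lesssim m\,\cE(v)+m^{-1}X,
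$$
with constants independent of $m$. Choosing $m$ large, we conclude that
\begin{equation}\label{3.8}
X+Z\lesssim\cE(v).
\end{equation}

\smallskip\noindent\textbf{Step 4: Conclusion.}
Assign each $Q\in\cF$ to the smallest $S\in\cS$ that contains it.

Suppose first that $Q$ is $S$-bad. Then $3Q\not\subseteq S$, since otherwise $Q$ would lie in a child of $S$. Thus $d_S\le\ell(Q)$ on $Q$, and $\alpha_Q\le\ell(Q)^{n-2}\le64\,\ell(Q)^{-2}\|g_S\|^2_{L^2(Q)}$. Summing a geometric series at each point, we see that these cubes contribute $\lesssim\|g_S/d_S\|^2_{L^2(S)}$. By \eqref{3.4} and \eqref{3.8}, the sum over $S$ is $\lesssim\cE(v)$.

Suppose next that $Q$ is not $S$-bad. The matrix $B=\av{f_S}{Q}$ satisfies $|B-\av{v}{Q}I_N|\le1/8$, so it is invertible and $B^{-1}$ has operator norm at most $8$. For $|\zeta|=1$, the function $f_SB^{-1}\zeta$ is a solution in $Q$ with mean $\zeta$. Hence \eqref{3.1} gives
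$$
\alpha_Q\lesssim\rho_Q(f_S)^2+\beta_Q|\av{\nabla f_S}{Q}|^2.
$$
By Lemma \ref{lA.1}\,$(ii)$, $(iii)$, these cubes contribute $\lesssim(1+K(\cF))\|\nabla f_S\|^2_{L^2(S)}$. Now sum over $S$ and use \eqref{3.8}.
\end{proof}

Lemma \ref{l3.3} controls the $\alpha_Q$ by the $\beta_Q$. We next control the $\beta_Q$ by the $\alpha_Q$, with a small factor that comes from test functions of small amplitude.

\begin{lemma}\label{l3.4}
There is $\kappa=\kappa(n,N,\lambda,\Lambda)\in(0,\kappa_0(n)]$ such that $K(\cF)\lesssim1$ for every finite family $\cF$ of $\kappa$-light cubes.
\end{lemma}

\begin{proof}
We use a parameter $\e=2^{-J}$ with $\e^2\kappa^{-3}\le1$, which will be chosen after $\kappa$.

\smallskip\noindent\textbf{Step 1: Test functions.}
Let $R$ be $\kappa$-light, with $\chi$ as in \eqref{3.2}, and let $\omega\in\C^{N\times n}$, $|\omega|=1$. Let $P$ range over the dyadic subcubes of $R$ of side $\e\ell(R)$. Take cutoffs $0\le\eta_P\le1$, supported in $2P$, with $\eta_P=1$ on $P$ and $|\nabla\eta_P|\lesssim1/\ell(P)$. Put
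$$
w_P=\chi\,\eta_P\,\omega(x-x_P),\qquad f_P=w_P-G_Pw_P.
$$
By \eqref{2.2}, $\cE(w_P)\lesssim|P|+\ell(P)^2\cE(\chi;2P)$, and hence $\sum_P\cE(w_P)\lesssim(1+\e^2\kappa^{-3})|R|\lesssim|R|$. Define $f$ and $D$ on $R$ by $f=f_P$ and $D=\nabla f_P$ on each $P$. Lemma \ref{l3.1}\,$(i)$ and Poincar\'e's inequality give
\begin{equation}\label{3.9}
\av{F}{R}\le C_1,\quad\text{where }F=|D|^2+(\e\ell(R))^{-2}|f|^2,
\end{equation}
and $C_1=C_1(n,N,\lambda,\Lambda)\ge1$ does not depend on $\kappa$ or $\e$. Since $\nabla G_Pw_P$ has mean zero on $P$, we have $\av{D}{P}=\av{\nabla w_P}{P}$. Therefore
\begin{equation}\label{3.10}
|\av{D}{R}-\omega|\le\av{1-\chi}{R}+C\e\ell(R)\av{|\nabla\chi|}{R}\le\kappa+C\e\kappa^{-3/2}.
\end{equation}
We now fix $\sigma=1/(32C_1)$, and then $\Gamma\ge1$ and $\kappa\le\min(\kappa_0(n),1/8)$ such that $C_1\Gamma^{-2}+4\kappa/3\le\sigma$. From here on, implicit constants may depend on $\Gamma$ and $\kappa$, but not on $\e$. We take $\e$ so small that the right-hand side of \eqref{3.10} is at most $1/4$.

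\smallskip\noindent\textbf{Step 2: Stopping cubes.}
Select the maximal cubes $Q\subseteq R$ with $\ell(Q)\le\e\ell(R)$ for which at least one of the conditions
\begin{equation}\label{3.11}
\Re(\omega,\av{D}{Q})<1/2,\qquad\av{F}{Q}>\Gamma^2,\qquad\av{\chi}{Q}<1/4
\end{equation}
holds. By \eqref{3.9} and \eqref{3.2}, the selected cubes satisfying the second or third condition have total measure at most $\sigma|R|$. Let $U$ be the union of those satisfying the first. Then
$$
\tfrac34|R|\le\Re\int_R(\omega,D)\,dx\le\tfrac12|R|+(C_1|R|)^{1/2}|R\backslash U|^{1/2},
$$
so $|R\backslash U|\ge2\sigma|R|$. Thus the selected cubes have total measure at most $(1-\sigma)|R|$.

\smallskip\noindent\textbf{Step 3: Conclusion.}
The Hahn--Banach theorem, applied to the seminorm $\xi\mapsto\delta_Q(\xi(x-x_Q))$, gives for each $Q$ a unit vector $\omega_Q$ with
\begin{equation}\label{3.12}
\beta_Q^{1/2}|(\omega_Q,\xi)|\le\delta_Q(\xi(x-x_Q)),\qquad\xi\in\C^{N\times n}.
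\end{equation}
Split $\cF$ into $\lesssim1$ classes $\cF_\omega$, indexed by unit vectors $\omega$, such that $|\omega_Q-\omega|\le1/(4\Gamma)$ for $Q\in\cF_\omega$.

Fix $\omega$ and $R\in\cF_\omega$, and apply Steps 1 and 2. Let $Q\in\cF_\omega$ be contained in some $P$ but in no selected cube. All three conditions \eqref{3.11} fail for $Q$, so $|(\omega_Q,\av{D}{Q})|\ge1/4$ and $|\av{f}{Q}|\le\Gamma\e\ell(R)$. Since $\delta_Q(f_P)=0$, \eqref{3.12} and \eqref{3.1} give
$$
\beta_Q\lesssim\rho_Q(f_P)^2+\e^2\ell(R)^2\alpha_Q.
$$
These cubes also satisfy $\av{\chi}{Q}\ge1/4$. By Lemma \ref{lA.1}\,$(ii)$, \eqref{3.9}, and Lemma \ref{l3.3} with $v=\chi$, their $\beta_Q$ add up to $\lesssim|R|+\e^2(1+K(\cF))|R|$.

The cubes $Q\subseteq R$ with $\ell(Q)>\e\ell(R)$ contribute at most $nJ|R|$. The cubes of $\cF_\omega$ contained in selected cubes contribute at most $(1-\sigma)K(\cF_\omega)|R|$. In the definition of $K(\cF_\omega)$ it suffices to consider $R\in\cF_\omega$, as one sees by passing to maximal cubes. Hence $\sigma K(\cF_\omega)\lesssim J+\e^2K(\cF)$. Summation over $\omega$ gives $K(\cF)\lesssim J+4^{-J}K(\cF)$, and it remains to fix $J$ sufficiently large.
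\end{proof}

\begin{proof}[Proof of Theorem \ref{t2.4}]
By splitting the components into real, imaginary, positive, and negative parts, it suffices to consider functions $u\zeta$ with $0\le u\in\cV$ and $|\zeta|=1$. Fix $\kappa$ as in Lemma \ref{l3.4}. Lemma \ref{l3.2} takes care of the cubes that are not $\kappa$-light. Let $\cF$ be any finite family of $\kappa$-light cubes. By \eqref{3.1},
$$
\delta_Q(u\zeta)^2\lesssim\rho_Q(u)^2+\beta_Q|\av{\nabla u}{Q}|^2+\alpha_Q\av{u}{Q}^2.
$$
By Lemma \ref{lA.1}\,$(ii)$, $(iii)$ and Lemma \ref{l3.4}, the first two terms have sum $\lesssim\cE(u)$ over $\cF$. If $\ell(Q)^{n-2}\av{u}{Q}^2\le16\rho_Q(u)^2$, the third term is dominated by the first.

Consider one of the remaining cubes. The affine function in the definition of $\rho_Q(u)$ is at least $\av{u}{Q}$ on half of $Q$. By Chebyshev's inequality, $u\ge\av{u}{Q}/2$ on at least a quarter of $Q$. Put
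$$
v_j=\min\big(1,(2^{-j}u-1)_+\big),\qquad j\in\mathbb Z.
$$
If $2^{j+2}\le\av{u}{Q}<2^{j+3}$, then $\av{v_j}{Q}\ge1/4$. By Lemmas \ref{l3.3} and \ref{l3.4}, the sum of the third terms over the remaining cubes is therefore bounded by a constant times
$$
\sum_j4^j\cE(v_j)\le\|\nabla u\|^2+\int\sum_{2^j<u}4^j\,d\mu\le\tfrac43\,\cE(u).
$$
As $\cF$ was arbitrary, the proof is complete.
\end{proof}

\section{Applications to Elliptic Operators with Singular Coefficients}\label{s4}

We begin with Dirichlet boundary conditions.

\begin{hypothesis}\label{h4.1}
$(i)$ Let $\Omega\subseteq\R^n$ be nonempty and open, and let $0\le W\in L^1_{\rm loc}(\Omega)$. Put
$$
\|u\|_W^2=\|\nabla u\|^2+\|W^{1/2}u\|^2,\qquad\cW=\{u\in W^{1,2}_0(\Omega)\,|\,\|u\|_W<\infty\}.
$$
$(ii)$ Let the entries of $a,B_1,B_2,V$ in \eqref{1.1} be $N\times N$ matrices of distributions on $\Omega$. Suppose that the form $\gq(f,g)=\langle Mg,\overline f\rangle$ satisfies, for some $0<\lambda\le\Lambda$,
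$$
|\gq(f,g)|\le\Lambda\|f\|_W\|g\|_W,\qquad\Re\gq(f,f)\ge\lambda\|f\|_W^2,\qquad f,g\in C_0^\infty(\Omega)^N.
$$
\end{hypothesis}

The space $C_0^\infty(\Omega)$ is dense in $\cW$. Indeed, it suffices to treat bounded $u\ge0$; one takes test functions $\phi_j\to u$ in $W^{1,2}$ and mollifies $\min(u,(\phi_j)_+)$. Thus $\gq$ extends to a closed sectorial form on $\cW^N$. We write $M$ also for the associated operator in $L^2(\Omega)^N$.

\begin{theorem}\label{t4.2}
Assume Hypothesis \ref{h4.1}. Then $\dom(M^{1/2})=\dom((M^*)^{1/2})=\cW^N$, and $\|M^{1/2}u\|\approx\|u\|_W$ with constants depending only on $n$, $N$, $\lambda$, and $\Lambda$.
\end{theorem}

\begin{proof}
Let $\mu=1_\Omega W\,dx+\infty_{\R^n\backslash\Omega}$. By \eqref{2.1}, $\cV=\cW$ and $\cE(u)=\|u\|_W^2$. Let $f,g\in\cW^N$ have disjoint supports, one of them compact. Choose smooth functions $\eta_1,\eta_2$ with disjoint supports, bounded together with their gradients, and equal to $1$ on the supports of $f$ and $g$, respectively. If $f_j\to f$ and $g_j\to g$ are test functions, then $\gq(f,g)=\lim_j\gq(\eta_1f_j,\eta_2g_j)=0$. Hence $\gq$ is local, and Theorem \ref{t2.2} applies.
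\end{proof}

\begin{corollary}\label{c4.3}
Let $N=1$, let $\Omega\subseteq\R^n$ be any nonempty open set, and let $a\in L^\infty(\Omega)^{n\times n}$ satisfy $\Re(\xi,a\xi)\ge a_1|\xi|^2$ a.e., with $a_1>0$.\\
$(i)$ If $B_1=B_2=0$, $V\in L^1_{\rm loc}(\Omega)$, and $|\arg V|\le\theta<\pi/2$, then $\dom(M^{1/2})=W^{1,2}_0(\Omega)\cap\dom(|V|^{1/2})$ and
$$
\big\|M^{1/2}u\big\|\approx\|\nabla u\|+\big\||V|^{1/2}u\big\|,
$$
with constants depending only on $n$, $a_1$, $\|a\|_{L^\infty}$, and $\theta$.\\
$(ii)$ Let $\mathfrak r$ be the form of $B_1\cdot\nabla+\dv(B_2\,\cdot\,)+V$ on $C_0^\infty(\Omega)$. Suppose that $\mathfrak r$ is bounded in the $W^{1,2}$-norm, and that $\Re\mathfrak r(f,f)\ge-b\|\nabla f\|^2-C\|f\|^2$ for some $b<a_1$. Then for $E>C$,
$$
\dom\big((M+E)^{1/2}\big)=\dom\big((M^*+E)^{1/2}\big)=W^{1,2}_0(\Omega).
$$
\end{corollary}

\begin{proof}
In $(i)$ take $W=|V|$. In $(ii)$ apply Theorem \ref{t4.2} to $M+E$ with $W=1$.
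\end{proof}

\begin{remark}\label{r4.4}
$(i)$ For $n\ge3$, the critical classes $B_j\in L^n+L^\infty$, $V\in L^{n/2}+L^\infty$ of \cite[Sect.\ 4]{GHN16} satisfy the assumptions of Corollary \ref{c4.3}\,$(ii)$ on every open set. The much larger class of coefficients with bounded form on $\R^n$ is characterized in \cite{MV06}.\\
$(ii)$ Let $n\ge3$ and let $a$ be as in Corollary \ref{c4.3}. By Hardy's inequality, Theorem \ref{t4.2} applies with $W=0$ if the only lower-order term is
$$
V=c|x|^{-2},\ \ c\in\C,\ \Re c>-a_1(n-2)^2/4,
$$
or
$$
B_1=\gamma x/|x|^2,\ \ -\infty<\gamma<a_1(n-2)/2.
$$
One obtains $\|M^{1/2}u\|\approx\|\nabla u\|$, however large $|c|$ or $|\gamma|$ may be. On $\R^n$ the norm of $|x|^{-1}(-\Delta+E)^{-1/2}$ is independent of $E$ by scaling, so the decay hypothesis of \cite[Theorem 2.4]{GHN16} fails here.
\end{remark}

We turn to other boundary conditions.

\begin{hypothesis}\label{h4.5}
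Let $G\subseteq\R^n$ be open. Suppose there are $r>0$ and finitely many open sets $U_j,G_j$ with the following properties. Each $G_j$ is $\R^n$ or the image of the half-space $\R^n_+$ under a bi-Lipschitz bijection of $\R^n$. One has $U_j\cap G=U_j\cap G_j$. Every ball of radius $r$ centered in $\overline G$ lies in some $U_j$.
\end{hypothesis}

This covers bounded Lipschitz domains, their exteriors, and Lipschitz graph domains. A function $u\in W^{1,2}(G)$ extends to $\R^n$ by local reflections. Since $G$ has positive lower density at every point of $\overline G$, the values of an extension are determined by $u$ q.e.\ on $\overline G$. For a capacitary measure $\mu$ on $\overline G$ we can thus define $\cE$ and $\cV\subseteq W^{1,2}(G)$ as in Section \ref{s2}, with Lebesgue integrals taken over $G$ and supports taken in $\overline G$.

\begin{theorem}\label{t4.6}
Assume Hypothesis \ref{h4.5}. Let $\mu$ be a capacitary measure on $\overline G$ with $\mu\ge1_G\,dx$, and let $\gq$ satisfy Hypothesis \ref{h2.1}\,$(ii)$, $(iii)$ on the corresponding space $\cV^N$. Then the conclusions of Theorem \ref{t2.2} hold, with constants depending also on $G$.
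\end{theorem}

\begin{proof}
We define solutions as before, and $\delta_Q$ by \eqref{2.3} with the norm of $L^2(Q\cap G)$. The proof of Lemma \ref{l2.5} applies without change. For any $t_0>0$, the part $t\ge t_0$ of the last integral in \eqref{2.5} is at most $C(t_0)\|u\|^2\le C(t_0)\cE(u)$. It therefore suffices to show that, for some $\ell_0>0$,
\begin{equation}\label{4.1}
\sum_{Q\in\cD_0,\ \ell(Q)\le\ell_0}\delta_{3Q}(u)^2\lesssim\cE(u).
\end{equation}

First let $G=\R^n_+$. For a function $f$ on $\R^n$, put $f_\pm(x)=f(x',\pm x_n)$, $x\in G$. The form
$$
\widehat\gq(f,g)=\gq(f_+,g_+)+\gq(f_-,g_-)
$$
satisfies Hypothesis \ref{h2.1} on $\R^n$, the measure being the sum of $\mu$ and its reflection. Let $Q\subset G$ belong to $\cD_0$, let $\widehat Q$ be its dyadic parent, and let $h$ be a $\widehat\gq$-solution in $3\widehat Q$. If $3Q\subset G$, then $h_+$ is a $\gq$-solution in $3Q$. Otherwise $3\widehat Q$ contains both $3Q$ and its reflection, and testing with even functions shows that $(h_++h_-)/2$ is a $\gq$-solution in $3Q$. In either case $\delta_{3Q}(u)\lesssim\widehat\delta_{3\widehat Q}(\widehat u)$, where $\widehat u$ is the even extension of $u$. By Theorem \ref{t2.4} and Lemma \ref{lA.1}\,$(i)$, $\sum_{Q\subset G}\delta_{3Q}(u)^2\lesssim\cE(u)$.

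Next let $G$ be a bi-Lipschitz image of $\R^n_+$. The change of variables preserves the hypotheses on $\mu$ and $\gq$, up to constants. If $3Q$ meets $G$, its preimage lies in $3Q'$ for some dyadic $Q'\subset\R^n_+$ of comparable size, and each $Q'$ occurs boundedly often. This gives \eqref{4.1}, with no restriction on $\ell(Q)$.

In the general case let $F_j=\{x\,|\,\dist(x,\R^n\backslash U_j)\ge r/4\}$. The functions in $\cV$ that vanish q.e.\ off $F_j$ form a space $\cV_j$ of the kind just treated on $G_j$, the measure being $\mu|_{F_j}+\infty_{\overline{G_j}\backslash F_j}$. Let $\delta^j$ refer to the restriction of $\gq$ to $\cV_j^N$. Choose a bounded Lipschitz function $\eta_j$ that equals $1$ where $\dist(\cdot,\R^n\backslash U_j)\ge r/2$ and $0$ where this distance is at most $r/3$. If $3Q$ meets $G$ and has diameter less than $r/2$, then it lies in the first of these regions for some $j$. The test functions supported in $3Q$ are then the same for $\cV$ and $\cV_j$, so $\delta_{3Q}(u)\le\delta^j_{3Q}(\eta_ju)$. Since $\cE(\eta_ju)\lesssim\cE(u)$, \eqref{4.1} follows.
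\end{proof}

\begin{remark}\label{r4.7}
Let $D\subseteq\overline G$ be any closed set and take $\mu=1_G\,dx+\infty_D$. By \eqref{2.1}, $\cV$ is the closure of $C_0^\infty(\R^n\backslash D)|_G$ in $W^{1,2}(G)$. This is the form domain for Dirichlet conditions on $D$ and Neumann conditions on $\partial G\backslash D$. Adding $|V|\,dx$ or $|b|\,dS$ to $\mu$, where $dS$ is surface measure, one includes any measurable potential $V$ or Robin coefficient $b$ with values in a sector $|\arg z|\le\theta<\pi/2$.
\end{remark}

\section{A Counterexample for Neumann Boundary Conditions}\label{s5}

In this section we show that the analog of Theorem \ref{t4.2} for Neumann boundary conditions is false.

\begin{theorem}\label{t5.1}
Let $n\ge2$ and $0<\theta<\pi/4$. There exist a bounded, simply connected domain $\Omega\subset\R^n$ and a measurable function $a:\Omega\to\{e^{i\theta},e^{-i\theta}\}$ such that the operator $T$ associated with
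$$
\gq(f,g)=\int_\Omega a\,\overline{\nabla f}\cdot\nabla g\,dx,\qquad f,g\in W^{1,2}(\Omega),
$$
satisfies $W^{1,2}(\Omega)\not\subseteq\dom(T^{1/2})$ and $\dom(T^{1/2})\neq\dom((T^*)^{1/2})$.
\end{theorem}

For real-valued $U\in W^{1,2}(\Omega)$ we consider the curve
$$
y_U(s)=\gq\big(U,s(T+s)^{-1}U\big)=\big(U,sT(T+s)^{-1}U\big),\qquad s>0.
$$
Its derivative is $(T^*(T^*+s)^{-1}U,T(T+s)^{-1}U)$, and $T^*$ is the complex conjugate of $T$. Thus \eqref{2.5} gives
\begin{equation}\label{5.1}
\int_0^\infty|y_U'(s)|\,ds\le C\big\|T^{1/2}U\big\|^2\quad\text{if }U\in\dom\big(T^{1/2}\big).
\end{equation}
We shall arrange for these curves to be arbitrarily long, starting with a discrete model.

A \emph{network} is a finite tree with a root $o$ that has exactly one neighbor, together with an enumeration $v_1,\dots,v_p$ of the other leaves, and weights $\gamma_e=c_ea_e$ on the edges, where $c_e>0$ and $a_e=e^{\pm i\theta}$. We write $c_o$ for the value of $c_e$ on the edge at the root. For functions on the vertices put
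$$
\gn(\phi,f)=\sum_e\gamma_e\,\overline{d\phi(e)}\,df(e),
$$
where $df(e)$ is the increment of $f$ along $e$ away from the root. Let $u$ be the indicator function of $o$. For $0\le j\le p$, let $f_j$ be the unique function that agrees with $u$ on $\{o,v_1,\dots,v_j\}$ and satisfies $\gn(\phi,f_j)=0$ for all $\phi$ vanishing on this set. The number
$$
Y_j=\gn(u,f_j)=\gn(f_j,f_j)
$$
is the admittance of the network when the first $j$ leaves are grounded. One has $Y_0=0$, while $Y_j\ne0$ and $|\arg Y_j|\le\theta$ for $j\ge1$. Put $L=\sum_{j=1}^p|Y_j-Y_{j-1}|$.

\begin{lemma}\label{l5.2}
For every $k\in\mathbb N$ there is a network with $L>kc_o$.
\end{lemma}

\begin{proof}
Given a network, write $Y=Y_p$. Take $m$ copies of it with all weights divided by $m$, identify their roots, and enumerate the leaves copy by copy. Join the common root to a new root by an edge of weight $\gamma=|Y|e^{\pm i\theta}$. The sign is chosen so that $Y/\gamma=e^{i\varphi}$ with $\theta\le|\varphi|\le2\theta$. By the parallel and series laws, the admittances of the new network are, in order,
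$$
\Phi\Big(\frac{lY+Y_j}{m}\Big),\quad0\le l<m,\ 0\le j\le p,\qquad\text{where }\Phi(z)=\frac{\gamma z}{\gamma+z}.
$$
The last of them is $\widetilde Y=\Phi(Y)$, of modulus $|Y|/(2\cos(\varphi/2))$. As $m\to\infty$, the new length $\widetilde L$ converges to
$$
L\int_0^1|\Phi'(sY)|\,ds=L\int_0^1\frac{ds}{|1+se^{i\varphi}|^2}=L\,\frac{\varphi}{2\sin\varphi}.
$$
Consequently,
$$
\lim_{m\to\infty}\frac{\widetilde L}{|\widetilde Y|}=\frac{\varphi/2}{\sin(\varphi/2)}\,\frac L{|Y|}\ge\frac{\theta/2}{\sin(\theta/2)}\,\frac L{|Y|}.
$$
The factor on the right exceeds $1$. Starting with a single edge and iterating, we can thus make $\widetilde L/|\widetilde Y|$ arbitrarily large. Finally, the new root edge has $c_o=|Y|\le2|\widetilde Y|$.
\end{proof}

\begin{lemma}\label{l5.3}
For every $k\in\mathbb N$ there exist a bounded, simply connected polygon $\Omega_k\subset\{x_1>0\}\subset\R^2$, an open segment $\Sigma_k\subset\partial\Omega_k\cap\{x_1=0\}$, a function $a_k:\Omega_k\to\{e^{\pm i\theta}\}$, and a nonzero real function $U_k\in W^{1,2}(\Omega_k)$ vanishing on $\Sigma_k$, with the following property. If $\Omega\supset\Omega_k$ is open, $\Omega\cap\partial\Omega_k=\Sigma_k$, and $a:\Omega\to\{e^{\pm i\theta}\}$ is a measurable extension of $a_k$, then $U_k$, extended by zero, satisfies
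\begin{equation}\label{5.2}
\int_0^\infty|y_{U_k}'(s)|\,ds\ge k\|\nabla U_k\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Fix a network as in Lemma \ref{l5.2}.

\smallskip\noindent\textbf{Step 1: Masses.}
For $0<\tau<1$, let $m_o=1$, $m_{v_j}=\tau^{2j}$, and $m_v=\tau^{2p+2}$ at all other vertices. For $s>0$ let $f^s$ be the unique solution of
\begin{equation}\label{5.3}
\gn(\phi,f^s)+s\sum_vm_v\overline{\phi(v)}\,(f^s-u)(v)=0\quad\text{for all }\phi.
\end{equation}
Taking $\phi=f^s-u$ shows that $\Re\gn(f^s-u,f^s-u)$ and $s\sum_vm_v|f^s-u|^2(v)$ are bounded uniformly in $s$ and $\tau$. Put $s_j=\tau^{-2j-1}$, $0\le j\le p$. As $\tau\to0$, $s_jm_v$ tends to $\infty$ on $\{o,v_1,\dots,v_j\}$ and to $0$ elsewhere. Hence $f^{s_j}$ is bounded, and its only limit point is $f_j$. We fix $\tau$ so small that
\begin{equation}\label{5.4}
\sum_{j=1}^p\big|\gn(u,f^{s_j})-\gn(u,f^{s_{j-1}})\big|>kc_o.
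\end{equation}
Multiplying all $m_v$ by a small constant and dividing all $s_j$ by the same constant does not change the functions $f^{s_j}$.

\smallskip\noindent\textbf{Step 2: Rooms and passages.}
Choose bounded open intervals $I_v$ such that the intervals of the children of $v$ have disjoint closures contained in $I_v$. To a vertex $v$ at distance $d$ from the root we assign the room
$$
R_v=(2d+1,2d+1+b_v)\times I_v,\qquad b_v=m_v/|I_v|.
$$
It has area $m_v$, and by Step 1 we may assume $b_v<1$. For the edge $e$ from $v$ to a child $v'$, join the right side of $R_v$ to the left side of $R_{v'}$ by a horizontal rectangle. This passage has length $l_e=2-b_v$, is given the width $\e c_el_e$, and is centered at the height of the midpoint of $I_{v'}$. In the same way, join $\{x_1=0\}$ to $R_o$ by an entrance passage of length $1$ and width $\e^2$, whose left end is $\Sigma_k$. For small $\e>0$ these rectangles and their interfaces form a simply connected polygon $\Omega_k$. Let $a_k=a_e$ on the passage of $e$, and $a_k=e^{i\theta}$ elsewhere.

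For a vertex function $\phi$, let $\widetilde\phi$ be the continuous function on $\Omega$ that equals $\phi(v)$ on $R_v$, is affine in $x_1$ on each passage, and vanishes on $\Omega\backslash\Omega_k$. We put $U_k=\widetilde u$, so that $\|\nabla U_k\|^2=\e c_o+\e^2$.

\smallskip\noindent\textbf{Step 3: The limit $\e\to0$.}
Fix $s\in\{s_0,\dots,s_p\}$ and let $F=\e s(T+\e s)^{-1}U_k$. Then
\begin{equation}\label{5.5}
\gq(\Theta,F)+\e s(\Theta,F-U_k)=0,\qquad\Theta\in W^{1,2}(\Omega).
\end{equation}
The choice $\Theta=F-U_k$ gives $\|\nabla F\|=O(\e^{1/2})$ and $\|F-U_k\|=O(1)$. Here and below the bounds do not depend on $\Omega\backslash\Omega_k$ or on the values of $a$ there.

Let $f(v)$ be the mean of $F$ over $R_v$. The trace embedding $W^{1,2}(R_v)\to L^4(\partial R_v)$ and Poincar\'e's inequality give $\|F-f(v)\|_{L^4(\partial R_v)}=O(\e^{1/2})$. By H\"older's inequality, the mean of $F$ over the end of an adjacent passage of width $\e c_el_e$ is therefore $f(v)+O(\e^{1/4})$. We integrate $\partial_1F$ along each of these passages, and note that the entrance contributes $O(\e^{3/2})$ to $\gq(\widetilde\phi,F)$. For each fixed $\phi$ this yields
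\begin{align*}
\e^{-1}\gq(\widetilde\phi,F)&=\gn(\phi,f)+O(\e^{1/4}),\\
(\widetilde\phi,F-U_k)&=\sum_vm_v\overline{\phi(v)}\,(f-u)(v)+O(\e^{1/2}),
\end{align*}
where the second line uses that the passages have area $O(\e)$. By \eqref{5.5}, $f$ solves the invertible linear system \eqref{5.3} up to an error $O(\e^{1/4})$. Thus $f\to f^s$, and
$$
\e^{-1}y_{U_k}(\e s)=\e^{-1}\gq(\widetilde u,F)\to\gn(u,f^s).
$$
In view of \eqref{5.4}, inequality \eqref{5.2} holds once $\e$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5.1}]
Let $n=2$. A dilation of the plane preserves $\gq$ and only reparametrizes $y_U$, so both sides of \eqref{5.2} are invariant under dilations. We shrink $\Omega_k$ until its diameter is less than $2^{-k-3}$ and $\|U_k\|\le\|\nabla U_k\|$. We then translate it vertically so that $\Sigma_k$ is centered at $(0,2^{-k})$. The set
$$
\Omega=\big((-1,0)\times(0,1)\big)\cup\bigcup_{k\ge1}(\Omega_k\cup\Sigma_k)
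$$
is a bounded, simply connected domain. Let $a=a_k$ on $\Omega_k$, and $a=e^{i\theta}$ elsewhere.

If $W^{1,2}(\Omega)\subseteq\dom(T^{1/2})$, the closed graph theorem gives $\|T^{1/2}U_k\|\le C\|\nabla U_k\|$ for all $k$. This contradicts \eqref{5.1} and \eqref{5.2}. The last assertion follows from the theorem of Kato quoted in Remark \ref{r2.3}. For $n>2$, take $\Omega\times(0,1)^{n-2}$ and let $a$ and $U_k$ be independent of the new variables; the curves $y_{U_k}$ are unchanged.
\end{proof}

\appendix

\section{Some Facts on Dyadic Cubes}\label{sA}

A \emph{dyadic grid} is a family $\cD=\bigcup_{j\in\mathbb Z}\cD^j$, where, for some $c>0$, each $\cD^j$ is a lattice tiling of $\R^n$ by cubes of side $c2^{-j}$, and $\cD^{j+1}$ arises from $\cD^j$ by bisection. The following facts are known. Item $(i)$ is the three lattice theorem \cite{LN19}, and item $(ii)$ is a dyadic form of a result in \cite{Do85}.

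\begin{lemma}\label{lA.1}
Let $\cD$ be a dyadic grid and let $S\in\cD$.\\
$(i)$ The family $\{3Q\,|\,Q\in\cD\}$ is a union of $3^n$ dyadic grids.\\
$(ii)$ For $f\in W^{1,2}(S)$ one has $\sum_{Q\in\cD,\,Q\subseteq S}\rho_Q(f)^2\le C(n)\|\nabla f\|^2_{L^2(S)}$.\\
$(iii)$ If $b_Q\ge0$ and $\sum_{Q\subseteq R}b_Q\le K|R|$ for all $R\in\cD$, then
$$
\sum_{Q\in\cD,\,Q\subseteq S}b_Q|\av{f}{Q}|^2\le4K\|f\|^2_{L^2(S)}.
$$
$(iv)$ For $z\in W^{1,2}_0(S)$ one has $\|z/d_S\|_{L^2(S)}\le2\|\nabla z\|$, where $d_S$ is the distance to $\R^n\backslash S$ in the maximum norm.
\end{lemma}

\begin{proof}
$(i)$ It suffices to take $n=1$. The triples of the intervals of one generation split into three tilings, according to the position of the left endpoint modulo $3$. Bisection maps these bijectively onto the three tilings of the next generation.

$(ii)$ Let $g=f-\av{f}{Q}-\av{\nabla f}{Q}(x-x_Q)$, which has mean zero on $Q$. By Bogovskii's theorem \cite[Sect.\ III.3]{Ga11}, or by integration if $n=1$, there is $\Theta\in W^{1,2}_0(Q)^n$ with $\dv\Theta=\overline g$ and $\|\nabla\Theta\|\le C\|g\|_{L^2(Q)}$. We have $\nabla g=\sum_{R\subseteq Q}\Delta_R\nabla f$ on $Q$, where $\Delta_R$ denotes the martingale difference on $R$. Each term has mean zero on $R$, so Poincar\'e's inequality gives
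$$
\|g\|^2_{L^2(Q)}=-\int_Q\nabla g\cdot\Theta\,dx\le C\sum_{R\subseteq Q}\ell(R)\|\Delta_R\nabla f\|\,\|\nabla\Theta\|_{L^2(R)}.
$$
The Cauchy--Schwarz inequality, first within each generation and then over the generations, yields
$$
\rho_Q(f)^2\le C\sum_{R\subseteq Q}\frac{\ell(R)}{\ell(Q)}\|\Delta_R\nabla f\|^2.
$$
Now sum over $Q$ and use the orthogonality of the $\Delta_R$.

Item $(iii)$ is the dyadic Carleson embedding theorem. Item $(iv)$ follows from the one-dimensional Hardy inequality, applied in each coordinate direction.
\end{proof}

\end{document}
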